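\documentclass[letterpaper, 11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{mathtools, amssymb, amsmath, amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\free}{\mathrm{free}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{Deterministic Online Transportation\\ and the Power of Detour Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The online transportation conjecture of Kalyanasundaram and Pruhs (1998) concerns servers stocked at $m$ sites of a metric space.
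It asserts that a deterministic algorithm can match requests to these servers with competitive ratio $2m-1$, however many servers each site holds.
We prove the conjecture by showing that the work function algorithm attains this optimal ratio, even if new servers arrive at the sites over time.
The same analysis shows that the work function algorithm is $(2n-3)$-competitive for the $k$-taxi problem on every $n$-point metric and for every $k$, and we give a matching lower bound.
Our potential has one term for each site.
The term is the offline optimum when a server costs the detour of visiting it on the way from that site to the request.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

We consider the online transportation problem of Kalyanasundaram and Pruhs~\cite{KPr98,KPr00}.
A metric space contains $m$ sites, each holding some number of servers.
Requests appear one by one at arbitrary points.
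The algorithm must immediately send an unused server to each request, and that server is then used up.
One may think of directing cars to $m$ garages of limited capacity.
The cost is the total distance between the requests and their servers, and the \emph{competitive ratio} is the worst-case ratio between this cost and that of the best offline assignment.

The problem is a close relative of the $k$-server problem~\cite{MMS90}, in which a server remains available at the point it has served.
Each problem has a simple lower bound for deterministic algorithms, and each lower bound was conjectured to be tight.

\begin{quote}
\textbf{Deterministic $k$-server conjecture~\cite{MMS90}:}\\
\emph{With $k$ servers, ratio $k$ is achievable on every metric.}
\end{quote}

\begin{quote}
\textbf{Online transportation conjecture~\cite{KPr98}:}\\
\emph{With $m$ sites, ratio $2m-1$ is achievable on every metric and for all capacities.}
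\end{quote}

Research on the first conjecture has centered on the \emph{work function algorithm} (WFA).
Koutsoupias and Papadimitriou~\cite{KPa95} discovered that work functions are quasi-convex and derived the ratio $2k-1$.
Their framework led to the optimal ratio in many special cases (see Coester and Koutsoupias~\cite{CK21}).
Huang and Zhang~\cite{HZ22} extended it to three servers on a circle.
They also showed that the standard argument fails for three servers on general metrics, for every potential in a natural class.
Recently, Coester, Koutsoupias, and Zbysi\'nski~\cite{CKZ26} proved that the WFA is $k$-competitive, using an algebraic representation of work functions.

This does not settle the second conjecture, which asks for a ratio independent of the number of servers.
When every site holds one server, the problem is online metric matching, and the optimal ratio $2m-1$ was found by Kalyanasundaram and Pruhs~\cite{KPr93} and by Khuller, Mitchell, and Vazirani~\cite{KMV94}.
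For arbitrary capacities, even an $O(m)$ bound was open for more than two decades.
Harada and Itoh~\cite{HI25} obtained the first one, namely $8m-5$.
Arndt, Moseley, Pruhs, and Uetz~\cite{AMPU25} gave a simpler algorithm with ratio $8m-7$.

\subsection{Our Contributions}

We prove the online transportation conjecture: the WFA is $(2m-1)$-competitive on every metric, with no additive term.
Hence one algorithm is optimal for both problems.
Our theorem is stronger than the conjecture, because it allows new servers to arrive at the sites at any time.
See Section~\ref{sec:transportation}.

The proof is short and stays within the framework of quasi-convexity.
For a point $y$, Koutsoupias and Papadimitriou~\cite{KPa95} studied the minimum, over configurations, of the work function minus the total distance to $y$.
Through antipodes~\cite{Kou99}, this quantity is also the leading term of the potentials in~\cite{CK21,HZ22}.
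We shift it by the distances from $y$ to all servers and requests so far, which turns it into the offline optimum for a nonnegative \emph{detour} cost.
In this form it never decreases and never exceeds twice the true optimum, whatever the number of servers.
Moreover, the servers at $y$ itself have no detour, and this saving yields the exact constant.

We then apply the same potentials to other settings.
The main one is the $k$-taxi problem~\cite{FRR90}, in which a request is a ride and only the distance driven to the pickup point is charged.
We show that the WFA is $(2n-3)$-competitive on every $n$-point metric, and that this is optimal on a star for every $k \ge n-1$.
To our knowledge, the previous bounds for general $n$-point metrics all grow with $k$, even for randomized algorithms.
For $n$ equally spaced points on a circle, our ratio improves to $n-1$.
See Section~\ref{sec:detour}.

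\subsection{Further Related Works}

Koutsoupias and Nanavati~\cite{KN03} studied the WFA for online matching on the line.
They showed that its ratio is at least logarithmic and at most linear in the number of servers.
Raghvendra~\cite{Rag16} gave a related algorithm, based on augmenting paths, that is optimal for unit capacities on general metrics.
With randomization, Kalyanasundaram, Pruhs, and Stein~\cite{KPS23} obtained the ratio $O(\log^2 m)$ for arbitrary capacities.

For the $k$-taxi problem, Coester and Koutsoupias~\cite{CK19} proved a deterministic lower bound of $2^k-1$.
Coester, Huang, and Poon~\cite{CHP26} recently gave an $81^{k-1}$-competitive deterministic algorithm for all metrics.
On $n$-point metrics of aspect ratio $\Delta$, there are randomized algorithms with ratios $O((n\log k)^2\log n)$, by Bubeck, Buchbinder, Coester, and Sellke~\cite{BBCS21}, and $O(\log^3\Delta\,\log^2(nk\Delta))$, by Gupta, Kumar, and Panigrahi~\cite{GKP24}.

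Subtracting a Lipschitz function from the work function and then minimizing is also the basis of Sellke's algorithm for chasing convex bodies~\cite{Sel20}.
That work suggested to us that such minima can give bounds that are unaffected by adding and removing servers.

\section{Preliminaries}
\label{sec:preliminary}

Let $(\Omega,d)$ be a metric space.
A \emph{configuration} is a finite multi-set of points, and $\Omega^k$ is the set of configurations of size $k$.
We write $X+x$ and $X-x$ for adding and removing one copy of $x$.
For $X,Y\in\Omega^k$, let $d(X,Y)$ be the minimum cost of a perfect matching between them.
For a point $y$ and a finite nonempty set $C$, let:
\[
    d_y(X)=\sum_{x\in X}d(x,y)~,\qquad d(y,C)=\min_{c\in C}d(y,c)~.
\]

We use one model for all the problems in this paper.
An instance has an initial configuration of servers $X_0$ and a sequence of $T$ events, revealed one at a time.
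Event $t$ is of one of two kinds.
\begin{itemize}
    \item A \emph{request} at a point $r_t$. The algorithm chooses an available server, pays its distance to $r_t$, and loses that server. At least one server is available at each request.
    \item An \emph{arrival} at a point $s_t$. A new server becomes available at $s_t$ at no cost.
\end{itemize}
Let $R$ be the set of request times.
Let $X_t$ be the configuration of the algorithm's available servers after event $t$.
Its size $k_t$ does not depend on the algorithm.
We use the same symbol for a server or request and for its location.

The \emph{sites} are the points at which servers start or arrive.
Online transportation is the case with no arrivals.
In the $k$-taxi problem we have $|X_0|=k$, and a ride from $r$ to $s$ is a request at $r$ followed by an arrival at $s$.
The $k$-server problem is the case in which $r=s$ for every ride.

An \emph{assignment} for time $t$ matches each request among the first $t$ events to a distinct server that appeared before that request.
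Let $\cM_t$ be the set of these assignments.
For $M\in\cM_t$, let $\cost(M)=\sum_{(s,r)\in M}d(s,r)$, and let $\free(M)\in\Omega^{k_t}$ consist of the servers that have appeared by time $t$ and are not used by $M$.
The offline optimum is:
\[
    \OPT=\min_{M\in\cM_T}\cost(M)~.
\]
An algorithm with cost $\ALG$ is \emph{$\Gamma$-competitive} if $\ALG\le\Gamma\cdot\OPT+c$ for some $c$ that does not depend on the events.
It is \emph{strictly} $\Gamma$-competitive if $c=0$.
The transportation conjecture refers to the strict ratio, and all our upper bounds are strict.

\subsection{Work Functions and the Work Function Algorithm}

The work function at time $t$ gives the least cost of serving the requests so far and then moving the remaining servers to $X\in\Omega^{k_t}$:
\begin{equation}
    \label{eqn:work-function}
    w_t(X)=\min_{M\in\cM_t}\Big(\cost(M)+d\big(\free(M),X\big)\Big)~.
\end{equation}
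On a request $r_t$, the WFA follows the same rule as in the $k$-server problem.
It uses a server:
\[
    x_t\in\argmin_{x\in X_{t-1}}\Big(w_{t-1}(X_{t-1}-x+r_t)+d(x,r_t)\Big)~,
\]
breaking ties arbitrarily.
This takes at most one minimum-cost matching computation per site.
We define the \emph{extended cost} of the request as:
\begin{equation}
    \label{eqn:extended-cost}
    \nabla_t=\min_{x\in X_{t-1}}\Big(w_{t-1}(X_{t-1}-x+r_t)+d(x,r_t)\Big)-w_{t-1}(X_{t-1})~.
\end{equation}

The following properties are familiar from the $k$-server problem.
Appendix~\ref{app:work-function} proves them for our model.

\begin{lemma}[cf.\ Koutsoupias and Papadimitriou~\cite{KPa95}]
    \label{lem:work-function}
    Every instance has the following properties.
    \begin{enumerate}
        \item (Update) For $t\in R$ and $X\in\Omega^{k_t}$:
        \[
            w_t(X)=w_{t-1}(X+r_t)~.
        \]
        \item (Lipschitzness) For $0\le t\le T$ and $X,Y\in\Omega^{k_t}$:
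        \[
            w_t(X)\le w_t(Y)+d(X,Y)~.
        \]
        \item (Quasi-convexity) For $0\le t\le T$, $X,Y\in\Omega^{k_t}$, and $z\in Y$, there is $x\in X$ such that:
        \[
            w_t(X-x+z)+w_t(Y-z+x)\le w_t(X)+w_t(Y)~.
        \]
        \item (Extended Cost Lemma) The cost of the WFA satisfies:
        \[
            \ALG+\OPT\le\sum_{t\in R}\nabla_t~.
        \]
    \end{enumerate}
\end{lemma}

\subsection{Potential-based Approach}

By the Extended Cost Lemma, the WFA is strictly $\Gamma$-competitive if the extended costs sum to at most $(\Gamma+1)\OPT$.
We will charge most of each extended cost to a potential, and a remainder $e_t$ directly to the optimum.
That is, we look for $0=\Phi_0\le\Phi_1\le\dots\le\Phi_T$ such that:
\begin{align}
    \label{eqn:stepwise}
    \Phi_t-\Phi_{t-1}+e_t &~\ge~ \nabla_t~, && \forall t\in R~;\\
    \label{eqn:bounded}
    \Phi_T+\sum_{t\in R}e_t &~\le~ (\Gamma+1)\,\OPT~.
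\end{align}
In the $k$-server problem, the distance terms of a potential are absorbed into an additive constant.
We cannot afford this, since the bound must be strict and the number of servers is arbitrary.
The distance terms will have to cancel exactly.

\section{Deterministic Online Transportation}
\label{sec:transportation}

In this section, $S$ is the set of sites and $m=|S|$.
Requests may lie anywhere in $\Omega$.

\subparagraph*{Detours.}
For points $y,s,r\in\Omega$, the extra distance needed to visit $s$ on the way from $y$ to $r$ is:
\[
    \delta_y(s,r)=d(y,s)+d(s,r)-d(y,r)~.
\]
The triangle inequality and the definition give:
\begin{equation}
    \label{eqn:detour}
    0\le\delta_y(s,r)\le 2\,d(s,r)~,\qquad \delta_s(s,r)=0~.
\end{equation}

\begin{theorem}
    \label{thm:transportation}
    The WFA is strictly $(2m-1)$-competitive on every instance with $m$ sites, with or without arrivals.
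    In particular, the online transportation conjecture is true.
\end{theorem}

\begin{proof}
    For a point $y\in\Omega$, define its \emph{detour potential} as the offline optimum under the cost $\delta_y$:
    \begin{equation}
        \label{eqn:potential}
        \Phi_t(y)=\min_{M\in\cM_t}\sum_{(s,r)\in M}\delta_y(s,r)~.
    \end{equation}
    The key fact is that this potential pays for the requests near $y$.
    We prove it at the end of the section.

    \begin{lemma}
        \label{lem:key}
        For every $y\in\Omega$ we have $0=\Phi_0(y)\le\Phi_1(y)\le\dots\le\Phi_T(y)$.
        Further, for every $t\in R$:
        \[
            \Phi_t(y)-\Phi_{t-1}(y)+2\,d(r_t,y)\ge\nabla_t~.
        \]
    \end{lemma}

    We choose:
    \[
        \Phi_t=\sum_{y\in S}\Phi_t(y)~,\qquad e_t=2\,d(r_t,S)~.
    \]
    By Lemma~\ref{lem:key}, the potential starts at zero and none of its terms ever decreases.
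    Applying the second part of the lemma to a site nearest to $r_t$ gives Eqn.~\eqref{eqn:stepwise}.

    For Eqn.~\eqref{eqn:bounded}, let $M^*\in\cM_T$ be an optimal assignment.
    Every server $s$ lies at a site.
    By Eqn.~\eqref{eqn:detour}, that site contributes no detour, and each of the other $m-1$ sites contributes at most $2\,d(s,r)$.
    Hence:
    \[
        \Phi_T\le\sum_{(s,r)\in M^*}\sum_{y\in S}\delta_y(s,r)\le 2(m-1)\,\OPT~.
    \]
    Also, $d(r,S)\le d(s,r)$ for every $(s,r)\in M^*$, so:
    \[
        \sum_{t\in R}e_t\le 2\,\OPT~.
    \]
    Thus Eqn.~\eqref{eqn:bounded} holds with $\Gamma+1=2m$, and the Extended Cost Lemma gives $\ALG\le(2m-1)\OPT$.
\end{proof}

The ratio is optimal by the classical example of~\cite{KPr93,KMV94}.
Place one server at each leaf of a star with $m$ unit edges.
Request the center, and then, $m-1$ times, request the leaf whose server the algorithm has just used.
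The algorithm pays $1+2(m-1)$ and the optimum pays $1$.

To prove Lemma~\ref{lem:key}, we first express the detour potential through the work function.
Let $A_t$ be the multi-set of all servers that have appeared by time $t$, and let $Q_t$ be the multi-set of all requests up to time $t$.
Define:
\[
    \Psi_t(y)=\min_{X\in\Omega^{k_t}}\big(w_t(X)-d_y(X)\big)~.
\]

\begin{lemma}
    \label{lem:equivalence}
    For every $y\in\Omega$ and $0\le t\le T$, the minimum defining $\Psi_t(y)$ is attained, and:
    \[
        \Phi_t(y)=\Psi_t(y)+d_y(A_t)-d_y(Q_t)~.
    \]
\end{lemma}

\begin{proof}
    Fix $M\in\cM_t$.
    For every $X\in\Omega^{k_t}$, the triangle inequality gives:
    \[
        d\big(\free(M),X\big)-d_y(X)\ge-d_y\big(\free(M)\big)~,
    \]
    with equality at $X=\free(M)$.
    Since $\cM_t$ is finite, Eqn.~\eqref{eqn:work-function} shows that the minimum is attained and that:
    \[
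        \Psi_t(y)=\min_{M\in\cM_t}\Big(\cost(M)-d_y\big(\free(M)\big)\Big)~.
    \]
    An assignment $M$ covers all requests in $Q_t$ and all servers in $A_t$ except those in $\free(M)$.
    Therefore:
    \[
        \sum_{(s,r)\in M}\delta_y(s,r)=\cost(M)+d_y(A_t)-d_y\big(\free(M)\big)-d_y(Q_t)~.
    \]
    Minimizing over $M$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
    The only assignment for time $0$ is empty, so $\Phi_0(y)=0$.
    An assignment for time $t$, restricted to the requests among the first $t-1$ events, is an assignment for time $t-1$.
    Since detours are nonnegative, $\Phi_{t-1}(y)\le\Phi_t(y)$.

    For the second part, fix $t\in R$ and write $w=w_{t-1}$, $X=X_{t-1}$, and $r=r_t$.
    The argument adapts the duality lemma of~\cite{KPa95} to a point $y$ that may differ from the request.
    Let $B$ attain $\Psi_t(y)$.
    By the update rule:
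    \begin{equation}
        \label{eqn:minimizer}
        \Psi_t(y)=w(B+r)-d_y(B)~.
    \end{equation}
    Apply quasi-convexity to the configurations $X$ and $B+r$, with $z=r$.
    We get a server $x\in X$ such that:
    \begin{equation}
        \label{eqn:exchange}
        w(X-x+r)-w(X)\le w(B+r)-w(B+x)~.
    \end{equation}
    This server is a candidate in the minimum defining $\nabla_t$.
    Hence:
    \begin{align*}
        \nabla_t
        &\le w(X-x+r)-w(X)+d(x,r)
        \tag{Eqn.~\eqref{eqn:extended-cost}}\\
        &\le w(B+r)-w(B+x)+d(x,r)
        \tag{Eqn.~\eqref{eqn:exchange}}\\
        &\le w(B+r)-w(B+x)+d(x,y)+d(y,r)
        \tag{Triangle inequality}\\
        &=\big(w(B+r)-d_y(B)\big)-\big(w(B+x)-d_y(B+x)\big)+d(y,r)\\
        &\le\Psi_t(y)-\Psi_{t-1}(y)+d(y,r)
        \tag{Eqn.~\eqref{eqn:minimizer}}\\
        &=\Phi_t(y)-\Phi_{t-1}(y)+2\,d(y,r)~.
        \tag{Lemma~\ref{lem:equivalence}}
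    \end{align*}
    The last step uses $A_t=A_{t-1}$ and $Q_t=Q_{t-1}+r$.
\end{proof}

\section{Detour Potentials}
\label{sec:detour}

Lemma~\ref{lem:key} holds for every point $y$, whether or not it is a site.
We may therefore sum the detour potentials over any set of centers.
The WFA does not depend on this set, so we may choose it after seeing the whole instance.

\begin{theorem}
    \label{thm:general}
    For every instance, every finite set $C\subseteq\Omega$, and every assignment $M\in\cM_T$, the WFA satisfies:
    \[
        \ALG+\OPT\le\sum_{(s,r)\in M}\sum_{y\in C}\delta_y(s,r)+2\sum_{t\in R}d\big(r_t,\,C\cup X_{t-1}\big)~.
    \]
\end{theorem}

\begin{proof}
    Let $\Phi_t=\sum_{y\in C}\Phi_t(y)$ and $e_t=2\,d(r_t,C\cup X_{t-1})$.
    We check Eqn.~\eqref{eqn:stepwise}.
    Let $z$ be a point of $C\cup X_{t-1}$ nearest to $r_t$.
    If $z\in C$, apply Lemma~\ref{lem:key} with $y=z$.
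    If $z\in X_{t-1}$, then taking $x=z$ in Eqn.~\eqref{eqn:extended-cost} and using Lipschitzness gives $\nabla_t\le2\,d(z,r_t)=e_t$.
    Since no term of the potential decreases, Eqn.~\eqref{eqn:stepwise} holds in both cases.

    The Extended Cost Lemma now gives $\ALG+\OPT\le\Phi_T+\sum_{t\in R}e_t$.
    Finally, we bound each $\Phi_T(y)$ by using $M$ in Eqn.~\eqref{eqn:potential}.
\end{proof}

In the following applications, $M$ is an optimal assignment.

\begin{example}[Few Exhausted Sites]
    Call a site \emph{exhausted} if the WFA has no server there when some request appears.
    Let $C$ be the set of exhausted sites, and let $f=|C|$.
    At every request, $C\cup X_{t-1}$ contains all sites, so the last term in Theorem~\ref{thm:general} is at most $2\,\OPT$.
    By Eqn.~\eqref{eqn:detour}, the first term is at most $2f\cdot\OPT$.
    Hence, whatever the total number of sites:
    \[
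        \ALG\le(2f+1)\,\OPT~.
    \]
\end{example}

\begin{example}[Clustered Requests]
    For any set $C$ of $q\ge1$ points, Eqn.~\eqref{eqn:detour} gives:
    \[
        \ALG\le(2q-1)\,\OPT+2\sum_{t\in R}d(r_t,C)~.
    \]
    In particular, the WFA is $(2q-1)$-competitive when the requests occupy only $q$ distinct points, even if servers arrive anywhere.
    The star example of Section~\ref{sec:transportation} has $q=m$, so this bound is also tight.
\end{example}

\begin{example}[Prices and Convex Load Costs]
    Suppose that using a server $s$ at site $a\in S$ for a request $r$ costs $p_s+d(a,r)$, where $p_s\ge0$ is a known price.
    We model this by placing $s$ at a new point, joined to $a$ by an edge of length $p_s$.
    Then $\delta_y(s,r)=2p_s+\delta_y(a,r)$ for every $y\in S$.
    With $C=S$ and $m=|S|$, the pair $(s,r)$ contributes at most:
    \[
        2m\,p_s+2(m-1)\,d(a,r)+2\,d(a,r)=2m\big(p_s+d(a,r)\big)
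    \]
    to the bound in Theorem~\ref{thm:general}.
    The ratio is therefore still $2m-1$.

    This covers the case in which each site charges a nondecreasing convex function of its load that vanishes at load zero.
    Price the $j$-th server of the site at the $j$-th marginal cost.
    The optimum is unchanged, and the prices of any $j$ servers of the site add up to at least the cost of load $j$.
\end{example}

\subsection{\texorpdfstring{$k$-Taxi}{k-Taxi} on Finite Metrics}

Suppose now that $\Omega$ has $n\ge2$ points.
Let $D(x)=\sum_{y\in\Omega}d(x,y)$ be the total distance from $x$ to all points, and let $\lambda$ be its Lipschitz constant:
\[
    \lambda=\max_{x\ne x'}\frac{D(x)-D(x')}{d(x,x')}~.
\]
In $D(x)-D(x')$, the terms for $y=x$ and $y=x'$ cancel, and every other term is at most $d(x,x')$.
Hence $0\le\lambda\le n-2$.

\begin{theorem}
    \label{thm:taxi}
    For every $k$ and every $n$-point metric, the WFA is strictly $(n-1+\lambda)$-competitive for the $k$-taxi problem.
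    In particular, it is strictly $(2n-3)$-competitive.
\end{theorem}

\begin{proof}
    Apply Theorem~\ref{thm:general} with $C=\Omega$ and an optimal assignment.
    The last term vanishes.
    For every pair $(s,r)$ we have:
    \[
        \sum_{y\in\Omega}\delta_y(s,r)=n\,d(s,r)+D(s)-D(r)\le(n+\lambda)\,d(s,r)~.
    \]
    Hence $\ALG+\OPT\le(n+\lambda)\OPT$.
\end{proof}

Manasse, McGeoch, and Sleator~\cite{MMS90} showed that no deterministic $k$-server algorithm has ratio below $k$ on any metric with more than $k$ points.
Thus, on every $n$-point metric, the worst case over $k$ of the deterministic $k$-taxi ratio lies between $n-1$ and $n-1+\lambda$.
The two bounds meet when $D$ is constant.

\begin{corollary}
    Consider $n$ equally spaced points on a circle, or any other $n$-point metric on which $D$ is constant.
    The WFA is $(n-1)$-competitive for the $k$-taxi problem for every $k$, and this is optimal for $k=n-1$.
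\end{corollary}

\subsection{Limitation of Deterministic Algorithms}

A star has $\lambda=n-2$, and we show that Theorem~\ref{thm:taxi} is tight at this extreme too.
The example of Section~\ref{sec:transportation} does not apply directly, because a taxi that has served a ride remains in the space and can be used again.

\begin{theorem}
    \label{thm:lower-bound}
    Let $n\ge3$ and $k\ge n-1$.
    On the $n$-point star with unit edges, no deterministic $k$-taxi algorithm is $\Gamma$-competitive for any $\Gamma<2n-3$, even with an additive constant.
\end{theorem}

\begin{proof}
    Number the leaves $1,\dots,m$, where $m=n-1\ge2$.
    Let $X_0$ place all taxis at leaves, with at least one at each leaf.
    By Lemma~\ref{lem:normal-form} in Appendix~\ref{app:normal-form}, we may assume that the algorithm moves only the taxi that serves the ride, and that it uses a taxi at the pickup point whenever there is one.
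    All our rides end at leaves, so its taxis are always at leaves between rides.

    We construct phases that begin and end with both the algorithm and an offline solution at $X_0$.
    A phase opens with a ride from the center to leaf $1$.
    Let $Y$ be $X_0$ with one more taxi at leaf $1$, and let $Y_i$ be $Y$ with one taxi removed from leaf $i$.
    The algorithm pays $1$ and reaches some $Y_j$.
    For each leaf $i$, there is an offline solution that pays $1$ and reaches $Y_i$.

    \subparagraph*{Testing a leaf:}
    Suppose that the algorithm is at $Y_j$, and let $c\ge1$ be the number of taxis that $Y$ has at $j$.
    Pick a leaf $j'\ne j$.
    To \emph{test} $j$, issue $c$ rides from $j$ to $j'$, followed by $c$ rides from $j'$ to $j$.

    A solution at $Y_i$ with $i\ne j$ serves the test for free and returns to $Y_i$.
    The algorithm has only $c-1$ taxis at $j$.
    It therefore pays $2$ on the $c$-th ride, to fetch a taxi from some leaf $\ell\ne j$.
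    At that point it has at least $c$ taxis at $j'$.
    Indeed, it began with at least one there, delivered $c$, and took away at most one.
    It serves the remaining rides with these taxis and ends at $Y_\ell$.

    \subparagraph*{Completing the phase:}
    Whenever the algorithm is at $Y_j$, test $j$, unless $j$ is the only leaf not yet tested in this phase.
    Some leaf always remains untested.
    If the tests never stop, then the algorithm's cost is unbounded while the offline cost of the phase stays $1$, and we are done.

    Otherwise the tests stop with the algorithm at $Y_i$, where $i$ is the only untested leaf.
    There have been at least $m-1$ tests, so the algorithm has paid at least:
    \[
        1+2(m-1)=2n-3~.
    \]
    The offline solution at $Y_i$ has paid $1$.
    The two configurations now coincide, so rides from occupied leaves bring both back to $X_0$ at no cost.
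    Repeating the phases outweighs any additive constant.
\end{proof}

These instances have only $m=n-1$ sites.
Hence, when arrivals are allowed, the ratio $2m-1$ of Theorem~\ref{thm:transportation} remains optimal even if an additive constant is permitted.

\appendix

\section{Proof of Lemma~\ref{lem:work-function}}
\label{app:work-function}

Define a bipartite graph $G_t(X)$ as follows.
One side has a vertex for each server that has appeared by time $t$.
The other side has a vertex for each request up to time $t$, and one for each element of $X$, counted with multiplicity.
A request is adjacent to the servers that appeared before it, and an element of $X$ is adjacent to all servers.
Edge costs are distances.
By Eqn.~\eqref{eqn:work-function}, $w_t(X)$ is the minimum cost of a perfect matching in $G_t(X)$.

\paragraph*{Update.}
The request $r_t$ is adjacent to all servers that have appeared.
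Hence $G_t(X)$ and $G_{t-1}(X+r_t)$ are the same graph.

\paragraph*{Lipschitzness.}
This follows from Eqn.~\eqref{eqn:work-function} and $d(\free(M),X)\le d(\free(M),Y)+d(Y,X)$.

\paragraph*{Quasi-convexity.}
Let $N_X$ and $N_Y$ be optimal perfect matchings in $G_t(X)$ and $G_t(Y)$.
Form their union as a multigraph, in which the server and request vertices are shared and the elements of $X$ and $Y$ are all distinct vertices.
Every server and every request has one edge from each matching.
An element of $X$ has only an $N_X$-edge, and an element of $Y$ has only an $N_Y$-edge.

The component of $z$ is therefore a path with $z$ as an endpoint.
Starting from $z$, the path enters each server by an $N_Y$-edge and leaves it by an $N_X$-edge.
Its other endpoint is thus an element $x\in X$.
Exchange the edges of the two matchings along this path.
We obtain perfect matchings in $G_t(X-x+z)$ and $G_t(Y-z+x)$ whose costs add up to $w_t(X)+w_t(Y)$.

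\paragraph*{Extended Cost Lemma.}
For a request, $X_t=X_{t-1}-x_t$.
The update rule and the choice of $x_t$ give:
\[
    d(x_t,r_t)+w_t(X_t)-w_{t-1}(X_{t-1})=\nabla_t~.
\]
For an arrival, $X_t=X_{t-1}+s_t$.
Matching the new server to the new element at zero cost gives:
\[
    w_t(X_t)-w_{t-1}(X_{t-1})\le0~.
\]
Summing over all events, we get:
\[
    \ALG+w_T(X_T)-w_0(X_0)\le\sum_{t\in R}\nabla_t~.
\]
The claim follows because $w_0(X_0)=0$ and $w_T(X_T)\ge\OPT$.

\section{A Normal Form for Taxi Algorithms}
\label{app:normal-form}

The $k$-taxi problem is sometimes defined so that idle taxis may also move, at the cost of the distance.
The following standard simulation (cf.~\cite{MMS90}) shows that this helps neither the online algorithm nor the offline optimum.

\begin{lemma}
    \label{lem:normal-form}
    Every deterministic $k$-taxi algorithm, even one that moves idle taxis, can be simulated online at no greater cost by an algorithm that moves only the serving taxi and uses a taxi at the pickup point whenever there is one.
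\end{lemma}

\begin{proof}
    Let $X$ be the configuration of the new algorithm and $Z$ that of the simulated one.
    The distance $d(X,Z)$ starts at zero, and each paid move of the simulated algorithm increases it by at most the cost of that move.

    On a ride from $r$ to $s$, first let the simulated algorithm move, so that $r\in Z$.
    Take a minimum-cost matching between $X$ and $Z$.
    If $r\in X$, the triangle inequality lets us choose it so that a copy of $r$ in $X$ is matched to a copy of $r$ in $Z$, and we let $x$ be that copy in $X$.
    Otherwise let $x\in X$ be the partner of any copy of $r$ in $Z$.
    The new algorithm serves the ride with $x$ and pays $d(x,r)$.
    Afterwards:
    \[
        d(X-x+s,\,Z-r+s)\le d(X,Z)-d(x,r)~.
    \]
    The decreases of $d(X,Z)$ thus pay for the new algorithm.
    Since this distance is never negative, the new algorithm's total cost is at most that of the simulated one.
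\end{proof}

\end{document}
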